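# Critical points of semilinear Dirichlet problems on convex domains: uniqueness in the plane, counterexamples in all higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u>0$ solve $-\Delta u=f(u)$, with $f\ge0$ and zero boundary values, on a smooth bounded convex domain in $\mathbb R^n$. For $n=2$ we prove that $u$ has exactly one critical point and that the Hessian there is negative definite. No stability, symmetry, monotonicity or growth condition is assumed. For every $n\ge3$ we show that $u$ can have arbitrarily many local maxima, even when it minimizes the energy.

## 1. Introduction

Consider, on a bounded convex domain $\Omega\subset\mathbb R^n$, the problem
$$-\Delta u=f(u)\ \text{ in }\Omega,\qquad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{1}$$
For $n=2$ and $f\equiv1$, Steinerberger [S] estimated how negative the Hessian must be at the maximum. He asked what happens for general elliptic equations.

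For general $f$ it has not been known whether the maximum is nondegenerate, or even unique. Lions [L] suggested that all superlevel sets should be convex. This was disproved by Hamel, Nadirashvili and Sire [HNS], and for stable solutions by Zhang [Z]. The weaker conjecture that $u$ has a single critical point has remained open; see [GG, DG]. The main known cases are the following.

* Some nonlinearities admit a concavity principle, as in the torsion problem [ML], the first eigenfunction [BL] and sublinear powers [K].
* On domains symmetric in $n$ orthogonal hyperplanes, the conjecture follows from Gidas, Ni and Nirenberg [GNN].
* In the plane, Cabré and Chanillo [CC] proved uniqueness and nondegeneracy for $f\ge0$ and *semistable* solutions, meaning $-\Delta-f'(u)\ge0$, when $\partial\Omega$ has positive curvature. De Regibus, Grossi and Mukherjee [DGM] allowed the curvature to vanish.
* In the plane, all solutions for $f(u)=u^p$, $p>1$, are covered by the recent proofs of Dancer's conjecture [CLPZZ, BCDT]. These use the scaling invariance of that equation.

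Without convexity, both uniqueness and nondegeneracy fail already for $f\equiv1$ [GG, ELR].

We settle the conjecture for nonnegative $f$ on smooth convex domains, in every dimension.

**Theorem 1.** *Let $\Omega\subset\mathbb R^2$ be a bounded convex domain of class $C^{2,\alpha}$, and let $f\in C^{1,\alpha}_{\rm loc}([0,\infty))$ be nonnegative, where $0<\alpha<1$. Then every solution $u\in C^2(\Omega)\cap C(\overline\Omega)$ of (1) has exactly one critical point, and $D^2u$ is negative definite there.*

**Theorem 2.** *Let $n\ge3$ and $k\ge2$. There are a smooth bounded convex domain $\Omega\subset\mathbb R^n$ with positive principal curvatures, a smooth, positive, bounded, nondecreasing $f$, and a solution $u$ of (1) such that some superlevel set of $u$ has at least $k$ components. In particular $u$ has at least $k$ local maxima. Moreover, $u$ is a global minimizer of the energy, and hence semistable.*

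So the stability hypothesis of Cabré and Chanillo is unnecessary in the plane and insufficient in higher dimensions. Theorem 1 is qualitative: it gives no explicit Hessian bound of the kind in [S]. It does not cover sign-changing $f$ or domains with corners.

**Method.** To a planar solution we associate a one-parameter family of surfaces in $\mathbb R^3$ with positive mean curvature. Convexity of $\Omega$ lets us close them up into immersed spheres with flat bottoms. At one end of the family the sphere is embedded, and mean convexity then forces every sphere in the family to bound an immersed solid. A saddle point of $u$ would produce a sphere that bounds no such solid.

For harmonic $u$ the surfaces are minimal (compare Traizet [T]), and the family is the López–Ros deformation [LR]. The strategy of contradicting Alexandrov embeddedness along that deformation is due to Ros [R]. The new ingredients here are its extension to semilinear equations and the construction of the flat bottom.

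Sections 2–5 prove the following generic case. Section 6 deduces Theorem 1. Section 7, which is independent, proves Theorem 2.

**Proposition 3.** *Let $n=2$. Suppose that $\partial\Omega$ is smooth with positive curvature, that $f$ is smooth and positive, and that the solution $u$ is a Morse function with distinct critical values. Then $u$ has no saddle point.*

## 2. The surfaces

In Sections 2–5 we assume the hypotheses of Proposition 3 and suppose that $u$ has a saddle.

Let $q$ be the critical point with the lowest value, $s_*=u(q)$. For $0\le s<s_*$ the level set $\{u=s\}$ is a Jordan curve enclosing all critical points. Since $\Delta u<0$, the point $q$ is not a local minimum. If it were a local maximum, a level curve just below $s_*$ would be a small loop around $q$, and $q$ would be the only critical point. So $q$ is a saddle. Choose coordinates with $q=0$ and
$$u=s_*+\tfrac12(ax_1^2-bx_2^2)+O(|x|^3),\qquad b-a=f(s_*),\quad b>a>0.$$

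Put $F(s)=\int_0^sf$, $\rho=|\nabla u|$, $P=\frac12\rho^2+F(u)$ and $E_*=F(s_*)$. Then
$$P=E_*+\tfrac{ab}2|x|^2+O(|x|^3), \tag{2}$$
so $q$ is a strict local minimum of $P$.

Where $\rho>0$, write $\nu=-\nabla u/\rho=(\cos\theta,\sin\theta)$ and $\tau=\nu^\perp$, where $\perp$ is rotation by $+\pi/2$. The curvature of the level curves is $\kappa=\partial_\tau\theta$. The equations $\operatorname{div}(\rho\nu)=f(u)$ and $\operatorname{curl}(\rho\nu)=0$ read $\partial_\nu\rho=f(u)-\rho\,\partial_\tau\theta$ and $\partial_\tau\rho=\rho\,\partial_\nu\theta$. They give the following identities, known from the study of steady Euler flows (see [HN]):
$$\nabla P=\rho^2(\nabla\theta)^\perp,\qquad \operatorname{div}(\rho^2\nabla\theta)=0. \tag{3}$$

The rows of the matrix $PI-\nabla u\otimes\nabla u$ are curl free. For instance,
$$\partial_2(P-u_1^2)+\partial_1(u_1u_2)=u_2(\Delta u+f(u))=0.$$
Hence for each $E\in\mathbb R$ there is a map $W_E:\overline\Omega\to\mathbb R^2$ with
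$$DW_E=(P-E)I-\nabla u\otimes\nabla u,\qquad W_E(0)=0.$$
Write $p=P-E$ and $G=F(u)-E$, so that $p=G+\rho^2/2$. Then
$$\partial_\tau W_E=p\,\tau,\qquad \partial_\nu W_E=(G-\tfrac12\rho^2)\nu,\qquad \det DW_E=p\,(G-\tfrac12\rho^2). \tag{4}$$
Finally, put $Z_E(s)=\int_0^s\sqrt{2(F-E)_+}$.

The mean curvature $H$ is the sum of the principal curvatures, positive for a round sphere with its outer normal.

**Lemma 4.** *On $\{G>0\}$ the map $X=(W_E,Z_E(u))$ is a conformal immersion. Its unit normal and mean curvature are*
$$N=\frac1p\Big(-\sqrt{2G}\,\nabla u,\ G-\tfrac12\rho^2\Big),\qquad H=\frac{2f(u)}{p\sqrt{2G}}>0. \tag{5}$$

*Proof.* The vectors $\partial_\nu X=((G-\rho^2/2)\nu,-\rho\sqrt{2G})$ and $\partial_\tau X=(p\tau,0)$ are orthogonal, have length $p$, and have cross product $p^2N$. Conformality and the formula for $N$ extend to critical points by continuity. Also
$$\Delta W_E=2f(u)\nabla u,\qquad \Delta Z_E(u)=-\frac{2f(u)}{\sqrt{2G}}\big(G-\tfrac12\rho^2\big).$$
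Comparing with $\Delta X=-p^2HN$ gives $H$. ∎

## 3. Fillings of immersed spheres

Let $S$ be a topological 2-sphere. An *immersed sphere* is a continuous pair $(X,N):S\to\mathbb R^3\times\mathbb S^2$ such that $X$ maps a neighbourhood of each point homeomorphically onto a $C^1$ surface with unit normal $N$. This gives $S$ a $C^1$ structure.

A *filling* is a compact $C^1$ three-manifold $M$ with boundary $S$, together with an immersion $\iota:M\to\mathbb R^3$ that extends $X$ and has $N$ as outer normal. We give $M$ the pulled-back flat metric, with length distance $d_M$. Lifts of paths through $\iota$ are determined by their initial points. The lift of a segment can be continued until it reaches $\partial M$.

The next lemma is a version of a known principle for mean convex surfaces; compare [R, HKS].

**Lemma 5.** *Let $(X_t,N_t)$ be a jointly continuous family of immersed spheres, with $t$ in an interval $I$. Suppose that there is an open set $\mathcal O\subset I\times S$ such that:*

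* *if $(t,x)\in\mathcal O$, then near $x$ the surface $X_t$ is smooth with $H>0$;*
* *if $X_t(x)=X_t(y)$ and $N_t(x)=-N_t(y)$, then $(t,x),(t,y)\in\mathcal O$.*

*If one member of the family has a filling, then all do.*

*Proof.* We show that existence of a filling is locally constant in $t$. Fix $t_0$, use the $C^1$ structure given by $X_{t_0}$, and fix a distance $d$ on $S$. Choose a $C^1$ unit vector field $e$ with $e\cdot N_{t_0}>0$, and put $T(x,r)=X_{t_0}(x)+re(x)$. For small $\delta>0$, the map $T$ is an immersion of $S\times[-\delta,\delta]$ that is injective on each set $\{y:d(x,y)\le2\delta\}\times[-\delta,\delta]$.

For $t$ near $t_0$, the map $X_t$ lifts through $T$ to a map close to $x\mapsto(x,0)$. By transversality, the first component of this lift is a local homeomorphism of $S$, hence a homeomorphism. After reparametrizing, we therefore have $X_t(x)=T(x,h_t(x))$ for $t$ in a compact neighbourhood $J$ of $t_0$. Here $h_t\in C^1$, and $h_t\to0$ uniformly as $t\to t_0$.

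By compactness there is $\mu\in(0,\delta)$ such that, whenever $t\in J$ and $|X_t(x)-X_t(y)|<\mu$:

1. $d(x,y)\notin[\delta,2\delta]$;
2. if $N_t(x)=-N_t(y)$, then $(t,x),(t,y)\in\mathcal O$.

We claim that in every filling $M$ of $X_t$ with $t\in J$,
$$d(x,y)\ge\delta\quad\Longrightarrow\quad d_M(x,y)\ge\mu. \tag{6}$$
Suppose not, and minimize $d_M(x,y)$ subject to $d(x,y)\ge\delta$. By property 1, the minimizing pair has $d(x,y)>2\delta$. A shortest path from $x$ to $y$ cannot meet $\partial M$ at an intermediate point, since that point would have $d$-distance greater than $\delta$ from $x$ or from $y$. So the path is a straight segment. By minimality it is orthogonal to $\partial M$ at both ends, so $N_t(x)=-N_t(y)$. By property 2, both ends have $H>0$.

Write the two sheets as graphs $\varphi_+>\varphi_-$ over a plane orthogonal to the segment. At the foot of the segment their gradients vanish, and $H>0$ gives $\Delta\varphi_+<0<\Delta\varphi_-$. Hence $\varphi_+-\varphi_-$ does not have a local minimum there. Nearby parallel segments lift to $M$, and some of them are shorter. This contradiction proves (6).

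Now lift to $M$ the inward segments $T(x,r)$, $h_t(x)-\mu/3\le r\le h_t(x)$. If a lift returned to $\partial M$, or if two lifts met, we would have distinct boundary points with $d_M<\mu$. By (6) they would satisfy $d<\delta$, contrary to the injectivity property of $T$. So the lifts form an embedded collar.

Shrink $J$ so that $|h_t|<\mu/10$ on it. For any $t'\in J$, replace the part $\{-\mu/5\le r\le h_t\}$ of the collar by $\{-\mu/5\le r\le h_{t'}\}$. The result is a filling of $X_{t'}$. ∎

## 4. Closing the surfaces

Fix $s_1>0$ such that $3s_1<s_*$ and $\kappa>0$ on $\{u\le3s_1\}$. Put $E_1=F(s_1)$. For $E\in[E_1,E_*]$ let $s_E=F^{-1}(E)$.

**Proposition 6.** *There is $\sigma>0$ with the following property. For every $E\in[E_1,E_*)$, the map $(W_E,Z_E(u))$ on $\{u\ge s_E-\sigma\}$ extends to an immersed sphere $X_E$ that has a filling. Outside $\{u>s_E\}$, this sphere lies at height zero and has normal $-e_3$.*

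It is essential that $\sigma$ does not depend on $E$. The proof takes five steps.

### Step 1. A uniform strip below the level $s_E$

There is $\sigma\in(0,s_1/2)$ such that, for all $E\in[E_1,E_*]$,
$$p>0\ \text{ on }\{u\ge s_E-2\sigma\},\quad\text{except at }q\text{ when }E=E_*. \tag{7}$$
Indeed, suppose that $P(x_j)\le E_j$ and $u(x_j)\ge s_{E_j}-o(1)$. Every limit point of $(x_j)$ is a critical point with $u\le s_*$, so $x_j\to q$. Then (2) forces $x_j=q$ and $E_j=E_*$ for large $j$.

Put $\bar s=s_E-2\sigma$. Take a smooth function $\zeta$ with $\zeta(-2\sigma)=1$ and $\zeta=0$ on $[-\sigma,\infty)$. On $\{u\ge\bar s\}$ define
$$X_E=\big(W_E-\varepsilon\zeta(u-s_E)\nabla u,\ Z_E(u)\big). \tag{8}$$
The set of pairs $(x,E)$ with $E\in[E_1,E_*]$ and $-2\sigma\le u(x)-s_E\le-\sigma$ is compact. On it, $p>0$ and $\det DW_E<0$. We can therefore fix $\varepsilon>0$ so small that, on this set, the horizontal part of (8) has negative Jacobian and
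$$\kappa+\frac p{\varepsilon\rho}>0. \tag{9}$$

From now on $E<E_*$. Then (8) is a $C^1$ immersion. On $\{\bar s\le u\le s_E\}$ it has height zero and negative horizontal Jacobian.

### Step 2. An auxiliary function

In this step $s\in[0,\bar s]$ and $p\ge0$ are independent variables, and $\rho=\sqrt{2(p+E-F(s))}>0$. We construct a smooth function $\lambda(s,p)$, depending continuously on $E$, such that
$$\lambda>0,\qquad\lambda_p>0,\qquad\lambda(\bar s,p)=\varepsilon\rho,\qquad \lambda_s+\rho-\frac p\rho=\frac{\rho p}{\lambda}\lambda_p. \tag{10}$$

For $t\ge0$, solve the system
$$p'=-\rho^2m,\qquad m'=\frac{f(s)\,m}{\rho^2},\qquad\lambda'=\frac p\rho-\rho$$
backwards from $s=\bar s$, with data $p=t$, $m=t/(\varepsilon\rho^2)$ and $\lambda=\varepsilon\rho$.

As $s$ decreases, $m$ stays between $0$ and its initial value. So $p\ge t$, and $p$ grows at most exponentially. The solution therefore exists on $[0,\bar s]$. Since $\rho^2>p$, we have $\lambda>0$. Using $\rho'=-\rho m-f/\rho$, we find
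$$(m\rho\lambda-p)'=-m\,(m\rho\lambda-p).$$
Hence $m\rho\lambda=p$ throughout.

The derivatives with respect to $t$ satisfy
$$-p_t'=2mp_t+\rho^2m_t,\qquad -m_t'=\frac{2fm}{\rho^4}p_t-\frac f{\rho^2}m_t,\qquad-\lambda_t'=\frac p{\rho^3}p_t.$$
Their initial values are $1$, $2(E-F(\bar s))/(\varepsilon\rho^4)$ and $\varepsilon/\rho$, all positive. The off-diagonal coefficients are nonnegative, so $p_t,m_t,\lambda_t$ remain positive as $s$ decreases.

For $t=0$ we have $p\equiv0$. Thus, for each $s$, the map $t\mapsto p$ is a diffeomorphism of $[0,\infty)$. Expressing $\lambda$ as a function of $(s,p)$ gives (10).

### Step 3. Extending the flat part

Let $A$ be the closed annulus $\{u\le\bar s\}$, and let $U=A\cap\{p\ge0\}$. Define
$$Y=W_E+\lambda(u,p)\,\nu\quad\text{on }U,\qquad V=\nabla\theta+\frac{p_+}{\lambda(u,p_+)}\,\tau\quad\text{on }A.$$
On $\{u=\bar s\}$ the map $(Y,0)$ agrees with (8).

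Write $dY=\omega_1\nu+\omega_2\tau$. By (4), $\nu\cdot dW_E=(\rho-p/\rho)\,du$. So (3) and (10) give
$$\omega_1=\lambda_p\Big(dP+\frac{\rho p}\lambda\,du\Big)=\lambda_p\rho^2\,V^\perp\!\cdot dx,\qquad \omega_2=p\,\tau\cdot dx+\lambda\,d\theta=\lambda\,V\cdot dx.$$
Consequently
$$\det DY=-\lambda\lambda_p\rho^2|V|^2. \tag{11}$$

We claim that $V$ has no zero in $A$. The field $V$ is Lipschitz. On $\{p>0\}$, the identity $d(dY)=0$ gives $d\omega_1=d\theta\wedge\omega_2$ and $d\omega_2=-d\theta\wedge\omega_1$. Hence
$$|\operatorname{div}V|+|\operatorname{curl}V|\le C|V|.$$
Almost everywhere on $\{p\le0\}$, the field $V$ and its derivatives agree with those of $\nabla\theta$, so the same bound follows from (3).

Thus $v=V_1-iV_2$ satisfies $\partial_{\bar z}v=cv$ with $c$ bounded. If $g$ is the Cauchy transform of $c$, then $g$ is continuous and $e^{-g}v$ is holomorphic. On both boundary curves of $A$ we have $V\cdot\tau>0$. On $\partial\Omega$ this holds because $\kappa>0$, and on the inner curve it is (9). So $v$ has the same winding number on the two curves, and the argument principle proves the claim.

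It follows that $\det DY<0$ on $U$. It also follows that $\nabla P\ne0$ on $\{P\le E\}$, a set contained in $A$ by (7). We define $X_E=(Y,0)$ on $U$.

### Step 4. The cap

Let $P_0(\theta)$ be the value of $P$ at the point of $\partial\Omega$ with normal angle $\theta$. By (3), $\theta$ is constant along gradient lines of $P$, and $\partial_\nu P=-\rho^2\kappa<0$ on $\partial\Omega$. Every descending gradient line in $\{P\le E\}$ reaches $\partial\Omega$, and every ascending one reaches the level $E$. Hence $(\theta,P)$ maps $\{P\le E\}$ homeomorphically onto $\{P_0(\theta)\le P\le E\}$. These sets may be empty.

Let $\xi(\theta)$ be the point with coordinates $(\theta,E)$ if $P_0(\theta)\le E$, and the boundary point with normal angle $\theta$ otherwise. Then $\xi$ is a counterclockwise Lipschitz Jordan curve, and it is the outer boundary of $U$. Put
$$K(\theta)=W_E(\xi(\theta))+\lambda\big(u(\xi(\theta)),0\big)\,\nu(\theta).$$
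Use (4) where $P_0>E$, and use (4) together with (10) at $p=0$ elsewhere. This gives
$$K'(\theta)=\begin{cases}\big(p/\kappa+\lambda(0,0)\big)\,\tau&\text{where }P_0>E,\\ \lambda(u(\xi),0)\,\tau&\text{a.e. where }P_0\le E.\end{cases}$$
So $K$ is a strictly convex closed curve with outer normal $\nu(\theta)$. Its average $o$ over $\theta$ is an interior point.

Attach to $\overline\Omega$ the disc $D=\{(\theta,P):-\infty\le P\le P_0(\theta)\}$, with $P=-\infty$ collapsed to a point. This gives a sphere $S$ that does not depend on $E$. The set $D_E=D\cup\{x\in\overline\Omega:P\le E\}$ is the disc $\{P\le\max(E,P_0(\theta))\}$, with boundary $\xi$. On it define $X_E=(\widehat Y,0)$, where
$$\widehat Y(\theta,P)=\begin{cases}o+e^{P-E}\big(K(\theta)-o\big),&P\le E,\\ K(\theta)+\big(\lambda(0,P-E)-\lambda(0,0)\big)\nu(\theta),&P\ge E.\end{cases}$$
The first formula fills the convex region bounded by $K$. The second moves outward along its normal rays, which are disjoint. Since $\lambda_p>0$, the map $\widehat Y$ is a homeomorphism onto a closed Jordan domain. It agrees with $Y$ on $\xi$, and $Y\circ\xi$ runs counterclockwise around this domain.

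Near each point of $\xi$, the map $Y$ extends to an orientation-reversing local diffeomorphism, by (11). It therefore sends the inner side of $\xi$ to the outer side of $Y\circ\xi$. So $Y$ and $\widehat Y$ glue to a local homeomorphism into the plane. The same holds across $\{u=\bar s\}$, where the Jacobians on both sides are negative.

We have obtained immersed spheres $X_E$, jointly continuous for $E\in[E_1,E_*)$. The normal is given by (5) on $\{u>s_E\}$, where the height is positive. Elsewhere the height is zero and the normal is $-e_3$. Two points with the same image and opposite normals must therefore both lie in $\{u>s_E\}$, where $H>0$. By Lemma 5, it remains to fill $X_{E_1}$.

### Step 5. Deforming to an embedded sphere

By (4), $W_{E_1}$ maps $\{u=s_1\}$ bijectively onto a convex curve. The flat part of $X_{E_1}$ is a local homeomorphism of a disc that is injective on the boundary. By degree, it is a homeomorphism onto the enclosed convex region.

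Choose smooth functions $\beta,\chi\ge0$ on $[s_1,\infty)$ such that:

* $\beta(s_1)=\chi(s_1)=0$;
* $\beta=0$ and $\chi=1$ on $[2s_1,\infty)$;
* $\beta'(s_1)\rho\ge1$ on $\{u=s_1\}$.

For $c\ge0$, put $E=E_1-c$ and consider on $\{u\ge s_1\}$ the map
$$\Big(\widetilde W,\ \int_{s_1}^u\sqrt{2(F-E_1+c\chi)}\Big),\qquad\widetilde W=W_E+c\beta(u)\nu.$$
On $\{u>2s_1\}$ it is a vertical translate of the surface in Lemma 4. On $\{s_1\le u\le3s_1\}$ we have $\partial_\tau\widetilde W=(p+c\beta\kappa)\tau$, so each level curve is mapped bijectively onto a convex curve. Along $\{u=s_1\}$, the gradient of the height vanishes and
$$\nu\cdot\partial_\nu\widetilde W=c-\tfrac12\rho^2-c\beta'(s_1)\rho<0.$$
So the map is a $C^1$ immersion, and it leaves its bottom curve horizontally and outward. Adding the flat convex region inside that curve gives a continuous family of immersed spheres. At $c=0$ this is $X_{E_1}$, up to parametrization.

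The height is strictly increasing in $u$. Self-intersections can therefore occur only in $\{u>3s_1\}$, where $H>0$, and Lemma 5 applies.

For large $c$, the matrix $DW_E$ is positive definite on the convex set $\overline\Omega$, so $W_E$ is injective. The sphere is then embedded, and $N$ is its outer normal because $N=e_3$ at the top. It has a filling by the Jordan–Brouwer theorem. This proves Proposition 6. ∎

## 5. A saddle prevents a filling

Take $E=E_*-\delta^2$ with $\delta>0$ small. By Proposition 6, $X_E=(W_E,Z_E(u))$ on a fixed neighbourhood of $q$. By (2), the maps $\delta^{-3}W_E(\delta x,\delta y)$ converge smoothly on compact sets to $w=(w_1,w_2)$, where
$$w_1=x\Big(1+\frac{a(b-2a)}6x^2+\frac{ab}2y^2\Big),\qquad w_2=y\Big(1-\frac{y^2}{3y_0^2}+\frac{ab}2x^2\Big),\qquad y_0=\sqrt{\frac2{b(2b-a)}}.$$
In the same coordinates, $\delta^{-2}(G-\rho^2/2)$ converges to
$$\psi=1+\frac{a(b-2a)}2x^2-\frac{y^2}{y_0^2}.$$

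**A vertical section.** On the $y$-axis, $w_1=0$ and $\partial_xw_1>0$. By the implicit function theorem, near the segment $\{0\}\times[-2y_0,2y_0]$ the zero set of the first component of $W_E$ is a curve
$$\gamma(y)=\delta\,(g_\delta(y),y),\qquad\gamma(0)=q,\qquad g_\delta\to0\text{ in }C^2.$$
Write $X_E(\gamma(y))=(0,\delta^3\eta(y),h(y))$.

The function $\eta$ is $C^2$-close to $y-y^3/(3y_0^2)$. So it has exactly two critical points $y_\pm$ and three zeros $z_-,0,z_+$, with
$$z_-<y_-<0<y_+<z_+.$$
Along $\gamma$, the vertical component $N_3$ of the normal has the sign of $\det DW_E$, which is the sign of $\eta'$. Thus $N_3\ge0$ exactly on $[y_-,y_+]$. In particular $h>0$ there.

The function $\delta^{-2}(u\circ\gamma-s_*)$ is $C^2$-close to $-by^2/2$ and is critical at $0$. So $h$ decreases as $y$ moves away from $0$, strictly as long as $h>0$.

**Claim.** *For small $\delta$, every point of $S$ whose image has first coordinate zero and height at most $h(0)$, and at which $N_3\ge0$, lies on $\gamma([y_-,y_+])$.*

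Such a point satisfies $s_E<u\le s_*$ and $\rho^2\le2G\le2\delta^2$. Since $q$ is nondegenerate and is the only critical point with $u\le s_*$, the point lies within $O(\delta)$ of $q$. As $\delta\to0$, any limit of the rescaled points satisfies $\psi\ge0$ and $w_1=0$. The factor multiplying $x$ in $w_1$ is at least $(2+\psi)/3>0$. So the limit has $x=0$ and $|y|\le y_0$. For small $\delta$ the point therefore lies on $\gamma$, and the claim follows.

**The contradiction.** Let $(M,\iota)$ be a filling of $X_E$. For $y\in(y_+,z_+]$, define $\hat y\in[0,y_+)$ by $\eta(\hat y)=\eta(y)$. Then $X_E(\gamma(\hat y))$ lies vertically above $X_E(\gamma(y))$.

Lift the segment between these points to $M$, starting at $\gamma(y)$. The lift enters the interior, because $N_3<0$ at its initial point. It can first return to $\partial M$ only at a point with $N_3\ge0$. By the claim, and since $\eta$ is injective on $[y_-,y_+]$, this cannot happen before the top of the segment. So the whole segment lifts, and its endpoint $\ell(y)\in M$ depends continuously on $y$.

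The paths $y\mapsto\ell(y)$ and $y\mapsto\gamma(\hat y)$ have the same image under $\iota$. As $y\downarrow y_+$, the length of the segment tends to zero, so both paths tend to $\gamma(y_+)$. By uniqueness of lifts they coincide. In particular $\ell(z_+)=q$.

Thus the lift of the downward vertical ray from $q$ first returns to $\partial M$ at $\gamma(z_+)$. The same argument on $[z_-,y_-)$ shows that it first returns at $\gamma(z_-)$. These points are distinct. This contradiction proves Proposition 3. ∎

## 6. Proof of Theorem 1

By Schauder theory and Hopf's lemma, $u\in C^{2,\alpha}(\overline\Omega)$ and $\rho>0$ on $\partial\Omega$. The field $\nabla u$ has degree one on $\partial\Omega$. It is therefore enough to prove that $\det D^2u>0$ at every critical point. Each critical point then has index one, so there is only one, and it is a nondegenerate maximum.

We will perturb a counterexample into the setting of Proposition 3. The operator $L=\Delta+f'(u)$ may have a nontrivial Dirichlet kernel $\mathcal K$. We compensate for it by moving a boundary arc, a device also used in [CLPZZ, BCDT].

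**Linear facts.** Fix an open arc $\Gamma\subset\partial\Omega$ with $\kappa>0$ on $\overline\Gamma$. Fix a compact neighbourhood $Q\subset\Omega$ of the critical set. Choose $0<\alpha''<\alpha'<\alpha$, and extend $f$ to a $C^{1,\alpha}$ function on $[-1,\max u+1]$. Consider
$$\mathcal F(\Phi,v,g)=\big(\Delta(v\circ\Phi^{-1})\big)\circ\Phi+g(v)\in C^{\alpha''}(\overline\Omega).$$
Here $\Phi\in C^{2,\alpha''}$ is near the identity, $v\in C^{2,\alpha''}$ is near $u$ and vanishes on $\partial\Omega$, and $g\in C^{1,\alpha'}$ is near $f$. The map $\mathcal F$ is $C^1$. Its zeros give positive solutions $v\circ\Phi^{-1}$ on $\Phi(\Omega)$.

We vary $\Phi$ by smooth vector fields $\Xi$ that vanish near $Q\cup(\partial\Omega\setminus\Gamma)$. The derivative of $\mathcal F$ in the direction $(\Xi,\dot v,0)$ is $Lw$, where $w=\dot v-\Xi\cdot\nabla u$. Let $\mathcal W$ be the space of these functions $w$, and let $\mathcal W_0=\{w\in\mathcal W:Lw=0\}$.

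(a) *$L$ maps $\mathcal W$ onto $C^{\alpha''}(\overline\Omega)$.*

By the Fredholm alternative, the image contains $\mathcal K^\perp$. If $\phi\in\mathcal K$ is orthogonal to the image, Green's formula gives $\partial_\nu\phi=0$ on $\Gamma$. Then $\phi=0$ by unique continuation.

(b) *At finitely many interior points of $Q$, the value, gradient and trace-free Hessian of an element of $\mathcal W_0$ can be prescribed arbitrarily.*

This is the usual Runge argument. Let $B$ be a union of small discs with disjoint closures, centred at the given points. Solutions of $Lw=0$ near $\overline B$ realize all such data, because on small discs they approximate any harmonic polynomial in $C^2$ after rescaling. By interior estimates, it suffices to approximate these local solutions in $L^2(B)$ by elements of $\mathcal W_0$.

Let $h\in L^2(B)$ be orthogonal to $\mathcal W_0$. Since $\mathcal K\subset\mathcal W_0$, we can solve $Lz=h$ with $z=0$ on $\partial\Omega$. A field $\Xi$ arises from an element of $\mathcal W_0$ exactly when $\int_\Gamma\rho\,(\Xi\cdot\nu)\,\partial_\nu\phi=0$ for all $\phi\in\mathcal K$. For such $\Xi$, Green's formula gives $\int_\Gamma\rho\,(\Xi\cdot\nu)\,\partial_\nu z=0$. After subtracting an element of $\mathcal K$ from $z$, we thus have $\partial_\nu z=0$ on $\Gamma$. Unique continuation gives $z=0$ outside $B$. So $h$ is orthogonal to every local solution, which proves (b).

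By (a), (b) and the implicit function theorem, with $\Xi$ in a finite-dimensional space, we obtain nearby solutions in two ways.

* We may prescribe small changes of $f$, of $\Phi$, and of the data in (b). The cost is a small additional motion of $\Gamma$, which keeps its curvature positive.
* Any finitely many elements of $\mathcal W_0$ are tangent to a $C^1$ family of solutions in which only $\Gamma$ moves.

**The perturbation.** Suppose that $\det D^2u(x_0)\le0$ at a critical point $x_0$. We make five successive small changes, lowering the Hölder exponent when necessary.

1. Keep $u(x_0)$ and $\nabla u(x_0)=0$ fixed, and increase the norm of the trace-free Hessian at $x_0$. The trace $-f(u(x_0))$ is unchanged, so $x_0$ becomes a nondegenerate saddle. A saddle survives all later changes.

2. Replace $f$ by a smooth function that is positive on the range of the solution. Place the origin in $\Omega$ and prescribe $\Phi(x)=x/(1+\eta|x|)$ near $\partial\Omega$, with $\eta>0$ small. This adds $\eta|x|$ to the gauge function of $\Omega$, so the new boundary has positive curvature.

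3. By (b) and compactness, choose $w_1,\dots,w_l\in\mathcal W_0$ whose gradients span $\mathbb R^2$ at every critical point. For the corresponding family $u_t$, $t\in\mathbb R^l$ small, zero is a regular value of $(t,x)\mapsto\nabla u_t(x)$. By Sard's theorem, $u_t$ is a Morse function for almost every $t$.

4. Use (b) to make the critical values distinct.

5. For small $\eta>0$, replace $\Omega$, $u$ and $f$ by $\{u>\eta\}$, $u-\eta$ and $f(\cdot+\eta)$. The boundary becomes smooth and keeps positive curvature.

The resulting solution contradicts Proposition 3. ∎

## 7. Proof of Theorem 2

We use a long domain with slowly varying cross-sections. Long domains also underlie the planar examples in [HNS, Z]. The new feature for $n\ge3$ is that the cross-sections need not be nested, so different parts of the nonlinearity can favour different cross-sections. The notation below is independent of the previous sections.

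### Thresholds

Let $\mathcal G$ be the class of functions $G(s)=\int_0^sg$, where $g\not\equiv0$ is smooth, bounded and nondecreasing, and vanishes on $(-\infty,c]$ for some $c>0$. For a bounded convex domain $\omega\subset\mathbb R^{n-1}$, put
$$\Lambda_G(\omega)=\inf\Big\{\frac{\frac12\int_\omega|\nabla v|^2}{\int_\omega G(v)}:\ v\in H_0^1(\omega),\ \int_\omega G(v)>0\Big\}.$$
By the Sobolev inequality there is $\gamma=\gamma(n)>0$ such that
$$\int_\omega G(v)\le Cr^2\min(r,1/r)^\gamma,\qquad r=\|\nabla v\|_2, \tag{12}$$
uniformly for $\omega$ contained in a fixed ball. So $r$ is bounded above and below along minimizing sequences, and the infimum is positive and attained.

A minimizer solves $-\Delta v=\Lambda_G\,g(v)$. It is positive and smooth in $\omega$, and continuous on $\overline\omega$. The functional $\Lambda_G$ is monotone under inclusion and homogeneous of degree $-2$. It is therefore continuous on convex bodies.

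For $z=(a,b)\in(0,\infty)^2$, put
$$R(z)=(-a,a)\times(-b,b)^{n-2},\qquad A(z)=a^{-2}+(n-2)b^{-2},\qquad\vartheta(z)=a^{-2}/A(z).$$
Rescaling to the cube $(-1,1)^{n-1}$ gives $\Lambda_G(R(z))=A(z)\,\phi_G(\vartheta(z))$, where
$$\phi_G(\vartheta)=\inf_v\frac{\frac12\int\big(\vartheta\,v_1^2+\frac{1-\vartheta}{n-2}|\nabla'v|^2\big)}{\int G(v)},\qquad0<\vartheta<1.$$
Here $v_1$ is the derivative in the first variable and $\nabla'$ is the gradient in the others. As an infimum of affine functions, $\phi_G$ is concave.

The function $\phi_G$ is not constant on any open interval. If it were, a minimizer for one $\vartheta$ in the interval would be a minimizer for all of them. Its Euler–Lagrange equation is affine in $\vartheta$, so it would also hold at $\vartheta=1$, giving $-v_{11}=\phi_G\,g(v)$. On a line in the first coordinate direction close to a lateral face, $v$ is small and $g(v)=0$. So $v$ would be affine on that line and zero at both ends, contrary to positivity.

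It follows that $\phi_G'$ exists and is nonzero outside a countable set.

Choose $G_j\in\mathcal G$ with $G_j'(s)\le s_+$ and $G_j'(s)\to s_+$. Then $\phi_{G_j}\to\pi^2/4$ pointwise, by Poincaré's inequality and by testing with a product of cosines. Choose $\vartheta_0$ at which all the derivatives $\phi_{G_j}'$ exist and are nonzero. By concavity they tend to zero. Hence the numbers $\phi_{G_j}'(\vartheta_0)/\phi_{G_j}(\vartheta_0)$ take infinitely many values. After relabelling, we have $G_1,\dots,G_k$ for which these numbers are $t_1<\dots<t_k$. Choose points $t_j'\in(t_j,t_{j+1})$ for $1\le j<k$.

### The cross-sections

Choose $z_0$ with $\vartheta(z_0)=\vartheta_0$, and a vector $z_1$ with $dA(z_1)=0$ and $d\vartheta(z_1)=-1$ at $z_0$. Fix $T>\max_i|t_i|$. For small $\eta>0$ and $|t|\le T$, put
$$z(t)=(1-\eta t^2/4)\,z_0+\eta t\,z_1.$$
Both components of $z(t)$ are positive and concave. So the set $\{(t,y):|t|<T,\ y\in R(z(t))\}$ is convex. Moreover,
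$$\log\Lambda_{G_i}(R(z(t)))=\log\Lambda_{G_i}(R(z_0))+\eta\big(t^2/2-t_it\big)+o(\eta).$$
For small $\eta$, the value at $t_i$ is strictly smaller than the value at every $t_j'$.

Approximate this convex set by a smooth convex domain $\mathcal C$ with positive principal curvatures, closely enough to preserve these inequalities. Let $\omega_t$ denote its sections. Multiplying each $G_i$ by a constant, we arrange that
$$\Lambda_{G_i}(\omega_{t_i})<1<\Lambda_{G_i}(\omega_{t_j'})\qquad\text{for all }i,j. \tag{13}$$

### The nonlinearity

For large $K$, put
$$F(s)=\sum_{i=1}^kK^{2i}G_i(s/K^i),\qquad e_t(v)=\int_{\omega_t}\Big(\tfrac12|\nabla v|^2-F(v)\Big).$$
By (13), there are $c>0$ and closed intervals $J_j\subset(t_j,t_{j+1})$ around $t_j'$ with the following property. For $t\in J_j$ and $v\in H_0^1(\omega_t)$, each summand of $\int F(v)$ is at most $(\frac12-2c)r^2$, where $r=\|\nabla v\|_2$.

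At most one index $i$ has $r/K^i\in(K^{-1/2},K^{1/2})$. By (12), every other summand is at most $CK^{-\gamma/2}r^2$. So we can fix $K$ such that
$$e_t(v)\ge c\|\nabla v\|_2^2\qquad\text{for }t\in J_j,\ v\in H_0^1(\omega_t). \tag{14}$$

All summands of $F$ are nonnegative. Hence the first inequality in (13) gives functions $w_i\in C_c^\infty(\omega_{t_i})$ with $e_{t_i}(w_i)<0$. Choose intervals $I_i$ around $t_i$, disjoint from all $J_j$, such that $\operatorname{supp}w_i\subset\omega_t$ for $t\in I_i$. Finally, $F$ vanishes on $(-\infty,c_0]$ for some $c_0>0$.

### The solution

For large $L$, let
$$\Omega=\{(Lt,y):(t,y)\in\mathcal C\},\qquad f=F'+1/L.$$
This $f$ is smooth, positive, bounded and nondecreasing. The energy $\int_\Omega\big(\frac12|\nabla u|^2-F(u)-u/L\big)$ has a minimizer $u\in H_0^1(\Omega)$, which is a smooth solution of (1).

Both $u$ and $|\nabla u|$ are bounded independently of $L$. Indeed, $f$ is uniformly bounded and $\Omega$ lies in a fixed slab, so $u\le C$. Next use the barrier $C(2d-d^2)$ on $\{d<1\}$, where $d$ is the distance to a supporting hyperplane. This gives $u\le C\operatorname{dist}(\cdot,\partial\Omega)$. Interior gradient estimates then bound $|\nabla u|$.

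Let $(J,w)$ be one of the pairs $(J_j,0)$ or $(I_i,w_i)$. Take a cutoff $\zeta(x_1)$ with bounded derivative, supported in $LJ$ and equal to one at distance at least $1$ from the ends of $LJ$. Comparing the energy of $u$ with that of $(1-\zeta)u+\zeta w(y)$ gives
$$\int_Je_t\big(u(Lt,\cdot)\big)\,dt\le\int_Je_t(w)\,dt+\frac CL. \tag{15}$$

For $J=I_i$, the right side is negative when $L$ is large. So $u>c_0$ somewhere in the slab $\{x_1\in LI_i\}$.

For $J=J_j$, (14) and (15) give some $t\in J_j$ with $\|\nabla_yu(Lt,\cdot)\|_2^2\le C/L$. By Poincaré's inequality and the uniform Lipschitz bound, $u<c_0$ on this entire cross-section when $L$ is large.

These $k-1$ cross-sections separate the $k$ slabs. Hence $\{u>c_0\}$ has at least $k$ components, and each contains a local maximum of $u$. ∎

## References

[BCDT] D. Bartolucci, P. Cosentino, R. Dutta, P.-D. Thizy, *Uniqueness of positive solutions of the planar Lane–Emden equation on bounded convex domains*, arXiv:2612.01713.

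[BL] H. Brascamp, E. Lieb, *On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems*, J. Funct. Anal. 22 (1976).

[CC] X. Cabré, S. Chanillo, *Stable solutions of semilinear elliptic problems in convex domains*, Selecta Math. 4 (1998).

[CLPZZ] H.-G. Chen, P. Luo, S. Peng, F. Zhong, Y. Zhou, *Uniqueness of positive solutions of the Lane–Emden equation in smooth convex planar domains*, arXiv:2611.39692.

[DG] F. De Regibus, M. Grossi, *On the number of critical points of stable solutions in bounded strip-like domains*, arXiv:2101.12652.

[DGM] F. De Regibus, M. Grossi, D. Mukherjee, *Uniqueness of the critical point for semi-stable solutions in $\mathbb R^2$*, Calc. Var. PDE 60 (2021).

[ELR] P. Edwards, E. Lundberg, K. Ramachandran, *Counterexamples to Magnanini's conjecture concerning critical points of the torsion function*, arXiv:2608.17081.

[GG] F. Gladiali, M. Grossi, *On the number of critical points of solutions of semilinear equations in $\mathbb R^2$*, arXiv:1907.09895.

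[GNN] B. Gidas, W.-M. Ni, L. Nirenberg, *Symmetry and related properties via the maximum principle*, Comm. Math. Phys. 68 (1979).

[HKS] L. Hauswirth, M. Kilian, M. U. Schmidt, *On mean-convex Alexandrov embedded surfaces in the 3-sphere*, arXiv:1407.2150.

[HN] F. Hamel, N. Nadirashvili, *Shear flows of an ideal fluid and elliptic equations in unbounded domains*, Comm. Pure Appl. Math. 70 (2017).

[HNS] F. Hamel, N. Nadirashvili, Y. Sire, *Convexity of level sets for elliptic problems in convex domains or convex rings: two counterexamples*, Amer. J. Math. 138 (2016).

[K] A. Kennington, *Power concavity and boundary value problems*, Indiana Univ. Math. J. 34 (1985).

[L] P.-L. Lions, *Two geometrical properties of solutions of semilinear problems*, Applicable Anal. 12 (1981).

[LR] F. J. López, A. Ros, *On embedded complete minimal surfaces of genus zero*, J. Differential Geom. 33 (1991).

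[ML] L. Makar-Limanov, *The solution of the Dirichlet problem for the equation $\Delta u=-1$ in a convex region*, Mat. Zametki 9 (1971).

[R] A. Ros, *Embedded minimal surfaces: forces, topology and symmetries*, Calc. Var. PDE 4 (1996).

[S] S. Steinerberger, *Topological bounds for Fourier coefficients and applications to torsion*, J. Funct. Anal. 274 (2018).

[T] M. Traizet, *Hollow vortices and minimal surfaces*, arXiv:1407.5308.

[Z] Y. R.-Y. Zhang, *Strictly stable solutions in uniformly convex planar domains may have nonconvex superlevel sets*, arXiv:2607.06031.
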